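\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{rema}[defi]{Remark}
\newtheorem*{exam}{Example}
\newtheorem*{clai}{Claim}
\numberwithin{equation}{section}

\title[The Morse index of phase transitions in $\RR^2$]{Two-sided estimates for the Morse index of phase transitions in $\RR^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

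\begin{document}

\begin{abstract}
We prove that the Morse index of every bounded solution of the Allen-Cahn equation in $\RR^2$ is comparable to $\int \sqrt{W(u)^2-\frac14|\nabla u|^4}$, and also to an explicit functional of the nodal set. The constants depend only on the double-well potential $W$. This is the counterpart of the equivalence of index and total curvature for minimal surfaces in $\RR^3$.
\end{abstract}

\maketitle

\section{Introduction}

Phase transitions in the plane are modeled by bounded solutions $u:\RR^2\to\RR$ of the Allen-Cahn equation
\begin{equation}\label{eq:ac}
\Delta u=W'(u).
\end{equation}
The simplest are the {\bf heteroclinic} solutions $H(\langle \bx,\be\rangle-a)$, where $|\be|=1$ and
\[ H'=\sqrt{2W(H)},\qquad H(0)=0. \]
We allow the same potentials as in \cite{Man}. They need not be even.

\begin{defi}
A double-well potential is a smooth function $W:\RR\to[0,\infty)$ such that:
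\begin{enumerate}
\item[(H1)] the zeros of $W$ are exactly $\pm1$;
\item[(H2)] $tW'(t)<0$ for $0<|t|<1$, and $W''(0)\ne0$;
\item[(H3)] $W''$ has a positive lower bound on $\{|t|>1-\alpha\}$ for some $\alpha\in(0,1)$.
\end{enumerate}
We write $\lambda_\pm\triangleq\sqrt{W''(\pm1)}$.
\end{defi}

\begin{exam}
For $W(t)=\frac14(1-t^2)^2$ one has $H(t)=\tanh(t/\sqrt2)$ and $\lambda_\pm=\sqrt2$.
\end{exam}

Solutions of \eqref{eq:ac} are critical points of $E(u;U)\triangleq\int_U\frac12|\nabla u|^2+W(u)$, whose second variation is
\[ \cQ(\zeta)\triangleq\int|\nabla\zeta|^2+W''(u)\zeta^2. \]

\begin{defi}[Morse index]
For $U\subseteq\RR^2$ open, $\ind(u;U)$ is the supremum of the dimensions of the subspaces of $C_c^\infty(U)$ on which $\cQ$ is negative definite. We put $\ind(u)\triangleq\ind(u;\RR^2)$, and call $u$ stable if $\ind(u)=0$.
\end{defi}

For complete two-sided minimal surfaces in $\RR^3$, it is known what the index measures. It is finite exactly when the total curvature is finite (Fischer-Colbrie \cite{FC}), and it is bounded above and below by constant multiples of the total curvature (Tysk \cite{Tysk}, Grigor'yan-Netrusov-Yau \cite{GNY}). For \eqref{eq:ac}, the curvature of the level sets cannot play this role: periodic solutions of one variable have straight level sets and infinite index. We will show that each of the next two quantities does.

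\begin{defi}\label{defi:AN}
Recall Modica's inequality $|\nabla u|^2\le2W(u)$ \cite{Mo85}, and set
\[ \cA(u;U)\triangleq\int_U\sqrt{W(u)^2-\tfrac14|\nabla u|^4},\qquad \cA(u)\triangleq\cA(u;\RR^2). \]
Let $\Sigma\triangleq\{u=0\}$. For $p\in\Sigma$, let $\varrho_\pm(p)\in[0,\infty]$ be the supremum of the radii of the open disks in $\{\pm u>0\}$ that have $p$ on their boundary (zero if there are none). Set
\[ \beta_\pm\triangleq e^{-\lambda_\pm\varrho_\pm},\qquad \beta\triangleq\beta_++\beta_-,\qquad \cN(u)\triangleq\sum_Q\sup_{\Sigma\cap Q}\beta, \]
where $Q$ runs over the unit lattice squares that meet $\Sigma$.
\end{defi}

The integrand of $\cA$ is the square root of the determinant of the stress-energy tensor. Equivalently, $\cA$ is area in the Hessian metric of the convex function $\psi$ in \eqref{eq:psi} below. Our main result is:

\begin{theo}\label{theo:main}
There is $C=C(W)$ such that every bounded solution of \eqref{eq:ac} in $\RR^2$ satisfies
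\[ C^{-1}\cA(u)\le\ind(u)\le C\cA(u),\qquad C^{-1}\cN(u)\le\ind(u)\le C\cN(u). \]
\end{theo}

Nothing is assumed about the energy, the ends, or the finiteness of these quantities. There is also a local version, which governs the growth of the index when it is infinite.

\begin{theo}\label{theo:local}
For every bounded solution in $\RR^2$ and every disk $B_R$ with $R\ge1$,
\[ C^{-1}\ind(u;B_R)\le\cA(u;B_R)\le C\big(\ind(u;B_{2R})+R\big),\qquad C=C(W). \]
\end{theo}

\begin{coro}\label{coro:main}
The conditions $\ind(u)<\infty$, $\cA(u)<\infty$ and $\cN(u)<\infty$ are equivalent. When they hold, $\Sigma$ is covered by at most $C(1+\ind(u))$ closed unit disks and nodal arcs. Each arc has total curvature at most $\frac1{100}$, and curvature at most $C\delta^{-2}$ at distance $\delta$ from its ends. Moreover, $E(u;B_R)\le C(1+\ind(u))R$ for all disks.
\end{coro}

\begin{exam}
If $\Sigma$ consists of $k\ge2$ lines meeting at equal angles, as for the saddle solutions of \cite{ACM}, then $\varrho_\pm(p)=|p|\tan\frac{\pi}{2k}$. Hence $\cN(u)$ and $\ind(u)$ are comparable to $k^2$.
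\end{exam}

\begin{rema}
Earlier work relates the index to the number of ends. Solutions with $2k$ ends have finite index (Kowalczyk-Liu-Pacard \cite{KLP}), which is at least $k-1$ (Mantoulidis \cite{Man}). Conversely, Wang-Wei \cite{WW} proved that finite index implies finitely many ends and linear energy growth; see \cite{III} for general potentials and explicit constants, and \cite{LWWW} for $\RR^3$. Corollary \ref{coro:main} recovers the planar bounds on ends and energy, though without explicit constants. For the sine-Gordon potential, Liu-Wei \cite{LW} used integrability to show that the index is $k(k-1)/2$. To our knowledge, for other potentials no geometric quantity was known to be comparable to the index.
\end{rema}

\begin{rema}
The proof borrows several ideas. The functions $z$, $r$ and the identity \eqref{eq:LG} below are used, for the quartic potential, by Liu-Luo-Wang-Wei-Wei-Wu \cite{L6}. The convex function $\psi$ is due to Smyrnelis \cite{Sm}, and K. Wang \cite{Wang} applied it to blow-downs. Our test functions make quantitative the principle that enlarging a nodal domain of a Jacobi field creates instability \cite{GG,Man}. Playing stability against the Toda interaction of neighboring layers is the strategy of \cite{WW}. We do not use the Toda reduction, however. In its place, the convexity of $\psi$ shows that Modica's defect is comparable to a log-convex function along any almost straight nodal arc, whatever the solution looks like nearby (Proposition \ref{prop:defect}).
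\end{rema}

\section{Modica's defect}\label{sec:defect}

Unless stated otherwise, $c,C>0$ depend only on $W$, and $a\asymp b$ means $ca\le b\le Ca$. Besides Modica's inequality, we use the following facts, the first three of which concern bounded solutions of \eqref{eq:ac} in $\RR^2$.
\begin{enumerate}
\item[(F1)] $R^{-1}E(u;B_R(\bx))$ is nondecreasing in $R$ \cite{Mo89}.
\item[(F2)] A stable solution is $\pm1$ or heteroclinic \cite{GG,AC}.
\item[(F3)] If $u(x,y)\to\pm1$ as $y\to\pm\infty$, uniformly in $x$, then $u$ is heteroclinic \cite{BHM,Fa}.
\item[(F4)] A positive solution of $\Delta v=\lambda^2v$ in $\RR^2$ has the form $\int_{|\be|=1} e^{\lambda\langle\bx,\be\rangle}d\mu(\be)$ with $\mu\ge0$ \cite{CL}. In particular $|\nabla\log v|\le\lambda$.
\end{enumerate}

By the maximum principle, either $u\equiv\pm1$, and there is nothing to prove, or $|u|<1$. Replacing $u$ by $-u$ and $W(t)$ by $W(-t)$ if necessary, we assume $\lambda_+\le\lambda_-$. The function $G\triangleq\sqrt{2W}$ is smooth on $[-1,1]$, with $G'(\pm1)=\mp\lambda_\pm$. Put
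\[ z\triangleq H^{-1}(u),\qquad r\triangleq1-|\nabla z|^2\in[0,1],\qquad P\triangleq2W(u)-|\nabla u|^2=G(u)^2r. \]
Then $\Delta z=G'(u)r$, so each derivative of $z$ of positive order is uniformly bounded. We have $|\nabla\log G(u)|\le C$, and $G(u)\asymp1-|u|\asymp e^{-\lambda_\pm|z|}$ where $\pm u\ge0$. The integrand of $\cA$ is comparable to $G(u)^2\sqrt r$.

From $W''=G'^2+GG''$ one computes
\begin{equation}\label{eq:LG}
(-\Delta+W''(u))\,G(u)=G''(u)P.
\end{equation}
Next, $P_x=2(u_xu_{yy}-u_yu_{xy})$ and $P_y=2(u_yu_{xx}-u_xu_{xy})$. This has three consequences. First, there is a function $\psi$ on $\RR^2$, necessarily convex, with
\begin{equation}\label{eq:psi}
\nabla^2\psi=\nabla u\otimes\nabla u+\tfrac12P\,\mathrm{Id},\qquad \Delta\psi=G(u)^2.
\end{equation}
Second, where $\nabla u\neq0$ we have $|\nabla u|^{-2}\nabla P=2(\theta_y,-\theta_x)$, with $\theta$ the argument of $\nabla u$. Taking the divergence,
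\begin{equation}\label{eq:P}
\cL P=0,\qquad \cL\triangleq\Delta+\Big\langle-2G'(u)\nabla z+\frac{\nabla r}{1-r},\nabla\,\cdot\,\Big\rangle.
\end{equation}
Third, the curvature of $\Sigma$ in the direction $\nu=\nabla u/|\nabla u|$ is
\begin{equation}\label{eq:kappa}
\kappa=-\frac{\partial_\nu P}{2|\nabla u|^2}.
\end{equation}

\begin{lemm}\label{lemm:harnack}
$|\nabla r|+|\nabla^2z|\le Cr$ on $\RR^2$.
\end{lemm}
\begin{proof}
This is clear where $r\ge\frac14$. Around any other point, $r\le\frac12$ on a disk of fixed radius. Harnack's inequality and interior estimates for \eqref{eq:P} give $|\nabla P|\le CP$, so $|\nabla r|\le Cr$. The identities $\nabla^2z\,\nabla z=-\frac12\nabla r$ and $\Delta z=G'(u)r$ then control all entries of $\nabla^2z$.
\end{proof}

In particular $|\kappa|\le Cr$ where $r\le\frac12$. If $r$ vanishes somewhere, then $u$ is heteroclinic, $\ind(u)=\cA(u)=\cN(u)=0$, and all our results hold. From now on we assume $r>0$.

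\begin{lemm}\label{lemm:far}
The set $\Sigma$ is nonempty. Let $\pm u(\bx)\ge0$, let $p$ be a point of $\Sigma$ nearest to $\bx$, and put $t=|\bx-p|$. For every $\eta>0$,
\begin{equation}\label{eq:far}
(1-\eta)t-C_\eta\le|z(\bx)|\le t,\qquad r(\bx)\le C_\eta e^{(2\lambda_\pm+\eta)t}r(p).
\end{equation}
Consequently,
\begin{equation}\label{eq:far2}
(G(u)^2\sqrt r)(\bx)\le Ce^{-ct}\sqrt{r(p)},\qquad (G(u)^3r)(\bx)\le Ce^{-ct}r(p).
\end{equation}
\end{lemm}
\begin{proof}
Take the sign $+$ and write $\lambda=\lambda_+$. Since $W''(0)<0$, small multiples of the first Dirichlet eigenfunction of a large fixed disk are subsolutions. So $u\ge c$ at the center of any such disk on which $u>0$. By (H2), the only entire solution with values in $[c,1]$ is $1$. Hence $\Sigma\neq\emptyset$ and, by compactness, $u(\bx)\to1$ uniformly as $t\to\infty$. Now $w=1-u$ satisfies $\Delta w=(\lambda^2+O(w))w$, and comparison with a radial solution on $B_{t-C_\eta}(\bx)$ gives the lower bound for $z$. The upper bound follows from $|\nabla z|\le1$.

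Next we show that, for $K$ large, $|\nabla\log r|\le2\lambda+\eta$ wherever $t\ge K$ and $r\le1/K$. Consider solutions and base points along which $t\to\infty$ and $r\to0$. By Lemma \ref{lemm:harnack}, $\nabla z$ subconverges locally to a constant unit vector $\be$, and $\cL$ to $\Delta+2\lambda\partial_{\be}$. Normalized to equal $1$ at the base point, $P$ subconverges smoothly to $e^{-\lambda\langle\bx,\be\rangle}v$ with $\Delta v=\lambda^2v$, and $r$ to $e^{\lambda\langle\bx,\be\rangle}v$. The assertion follows from (F4).

To get the second estimate in \eqref{eq:far}, follow the segment from $p$ to $\bx$. Use Lemma \ref{lemm:harnack} on its first $K$ units, then the assertion until $r$ reaches $1/K$, and then $r\le1$. Taking $\eta$ small gives \eqref{eq:far2}.
\end{proof}

\begin{defi}\label{defi:thin}
For small $\eps>0$, let $X_0$ be a maximal $1$-separated subset of $\Sigma\cap\{r\ge\eps\}$, and let $\Sigma_\eps\triangleq\Sigma\setminus\bigcup_{p\in X_0}\overline{B}_1(p)$.
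\end{defi}

On $\Sigma_\eps$ we have $r<\eps$. If $p\in\Sigma$ and $r(p)\le\eps$, then by Lemma \ref{lemm:harnack} the set $\Sigma\cap B_{10}(p)$ lies on a single graph of curvature $O(\eps)$. Thus $\Sigma_\eps$ is a union of curves, its length in any unit disk is at most $C$, and each circle $\partial B_1(p)$, $p\in X_0$, contains at most two endpoints of these curves. A point of $\Sigma$ at distance more than $3$ from $X_0$ is the midpoint of an arc of $\Sigma_\eps$ of length $2$. With \eqref{eq:far2} and Lemma \ref{lemm:harnack}, this gives
\begin{equation}\label{eq:A.nodal}
\cA(u)\le C\sum_Q\sup_{\Sigma\cap Q}\sqrt r\le C\Big(|X_0|+\int_{\Sigma_\eps}\sqrt r\,ds\Big).
\end{equation}

\section{Flat arcs}\label{sec:flat}

\begin{defi}
Let $\Lambda\ge2$. A compact arc $J\subset\Sigma$ of length $2L$ is {\bf $\Lambda$-flat} if $r\le\Lambda L^{-2}$ on $J$ and $L\ge L_0(\Lambda)$, where $L_0(\Lambda)$ is large enough for the arguments of this section. Its {\bf inner part} consists of the points at distance at least $L/\Lambda$, along $J$, from both ends.
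\end{defi}

In this section $J$ is $\Lambda$-flat, constants may depend on $\Lambda$, and $o(1)$ refers to $L\to\infty$ with $\Lambda$ fixed. Put the origin at the midpoint of $J$, with $\nabla u$ pointing in the direction $\be_y$ there. Over $[-L+1,L-1]$, the arc is the graph of a function $f$ with $|f|\le C$ and $|f'|\le C/L$. Set
\[ y_0\triangleq c\log L,\qquad T\triangleq(\log L)^2. \]
If $c$ is small, Lemma \ref{lemm:harnack} gives $r\le CL^{-3/2}$ for $|y|\le y_0$. Hence
\begin{equation}\label{eq:strip}
|\nabla z-\be_y|\le C/L,\quad z=y-f(x)+o(1)\qquad\text{for }|x|\le L-1,\ |y|\le y_0.
\end{equation}
The statements below hold for $|x|\le(1-\tau)L$, for any fixed $\tau>0$. We only need $\tau\ge1/(10\Lambda)$, and we leave this restriction on $x$ implicit.

\begin{lemm}\label{lemm:gap}
There are concave functions $d_\pm:[-L+1,L-1]\to[y_0,T]$ such that:
\begin{enumerate}
\item $\min\{|y|,d_\pm(x)-|y|\}-C\le\pm z(x,y)\le|y|+C$ for $0\le\pm y\le d_\pm(x)$;
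\item if $d_\pm(x)<T$, then $\dist((x,\pm d_\pm(x)),\Sigma)\le C$;
\item $\min\{2\varrho_\pm(x,f(x)),T\}=d_\pm(x)+O(1)$.
\end{enumerate}
\end{lemm}

By concavity $|d_\pm'|\le CT/L$, so $d_\pm$ varies by $o(1)$ on intervals of length $2T^3$.

\begin{proof}
We treat the sign $+$ and drop it from the notation. Subtract an affine function from $\psi$ so that $\psi(0,0)=\psi_x(0,0)=\psi_y(0,y_0)=0$. By \eqref{eq:psi}, \eqref{eq:strip} and Lemma \ref{lemm:harnack},
\[ 0\le\psi_{xx}(x,0)\le CL^{-2},\qquad|\psi_{xy}(x,y_0)|\le CL^{-1}e^{-2\lambda y_0},\qquad0\le\psi_{yy}\le G(u)^2. \]
So $|\psi(x,0)|\le C$ and $|\psi_y(x,y_0)|\le CL^{-c}$. Since $G(u)\le Ce^{-\lambda y}$ for $0\le y\le y_0$, we get $|\psi|\le C_1$ on $[-L+1,L-1]\times[0,y_0]$. For $y_0\le y\le T$,
\begin{equation}\label{eq:taylor}
\psi(x,y)=\psi(x,y_0)+o(1)+\int_{y_0}^y(y-y')\psi_{yy}(x,y')\,dy'.
\end{equation}
The set $S=\{\psi\le C_1+2\}\cap([-L+1,L-1]\times[0,T])$ is convex. It is therefore the region under the graph of a concave function $d\ge y_0$. By \eqref{eq:taylor}, $|\psi|\le C$ on $S$.

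If $B_{2R}(\bx)\subset S$, then testing $\Delta\psi=2W(u)$ with a cutoff function gives $E(u;B_R(\bx))\le\int_{B_R(\bx)}2W(u)\le C$. For $R\geq1$, (F1) yields $E(u;B_1(\bx))\le C/R$. So, given $\eta>0$, there is $C_2$ such that $w=1-u\le\eta$ at all points of $S$ at distance at least $C_2$ from $\partial S$. (These points form a connected set, and \eqref{eq:strip} determines the sign of $u$ on it.) In particular $w\le\eta$ on the rectangle
\[ |x-x_0|\le T^3,\qquad C_2+1\le y\le d(x_0)-C_2-1. \]
Let $e_1,\dots,e_4$ be the functions $e^{-\lambda\dist(\cdot,\text{side})}$ for its four sides, and let $\bar w=\eta\sum(2e_i-e_i^2)$. Then $\bar w\ge\eta$ on the boundary, and for $\eta$ small
\[ \Delta\bar w=\lambda^2\bar w-3\lambda^2\eta\sum e_i^2\le-W'(1-\bar w). \]
By (H3) and the maximum principle, $w\le\bar w$. Evaluating at $x=x_0$ and using $|\nabla z|\le1$ proves (1).

If $d(x)<T$, then $\psi(x,d(x))=C_1+2$, and \eqref{eq:taylor} gives $\int_{y_0}^d(d-y)G(u)^2dy\ge1$. By (1), $G(u)\le C(e^{-\lambda y}+e^{-\lambda(d-y)})$. As $T e^{-2\lambda y_0}=o(1)$, the range $y\le d-C_3$ contributes less than $\frac12$ when $C_3$ is large. So $G(u)\ge c$ at a point within $C_3$ of $(x,d(x))$, and (2) follows from \eqref{eq:far}.

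Finally, by (1) and \eqref{eq:strip}, the disk of diameter $d(x)-C$ tangent to $J$ from above at $(x,f(x))$ misses $\Sigma$. If $d(x)<T$, the tangent disk of diameter $d(x)+C$ contains the zero found in (2). This is (3).
\end{proof}

\begin{prop}\label{prop:defect}
Let $b_\pm\triangleq e^{-\lambda_\pm d_\pm}$. There are a constant $K$ and a bounded function $\Phi>0$ with $\Phi(\pm\infty)=0$ such that:
\begin{enumerate}
\item $P\le Cb_\pm+C(b_++b_-)\Phi(z)$ for $0\le\pm y\le\frac12d_\pm(x)+K$;
\item if $d_\pm(x)\le T-1$, then $b_\pm(x)\le Cr(x,f(x))$, and $z_y<-\frac12$ at the point $(x,\pm(\frac12d_\pm(x)+K))$.
\end{enumerate}
\end{prop}
\begin{proof}
We first locate the place where $\nabla z$ turns around.

\begin{clai}
Given $\eta>0$ there is $K$ such that, for large $L$, we have $|\nabla z-\be_y|\le\eta$ for $0\le\pm y\le\frac12d_\pm-K+1$. If $d_\pm(x)<T$, then also $|\nabla z+\be_y|\le\eta$ at $\pm y=\frac12d_\pm+K$.
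\end{clai}
\begin{proof}[Proof of claim]
Take the sign $+$. By \eqref{eq:strip} we may assume $y\ge y_0$. Suppose the claim fails along a sequence with $K\to\infty$ and $y_0\ge10K$. On the disk of radius $K/2$ around the offending point, Lemma \ref{lemm:gap} gives $z=y+O(1)$ in the first case and $z=d_+-y+O(1)$ in the second. The errors are independent of $K$, and $z\to\infty$. Thus $w=1-u$, normalized at that point, subconverges to a positive solution of $\Delta v=\lambda_+^2v$ bounded by $Ce^{-\lambda_+y}$, respectively $Ce^{\lambda_+y}$. By (F4), $v$ is that exponential. Since $\nabla z=-\nabla w/G(u)$, this is a contradiction.
\end{proof}

Choose $c_*$ so that $\int_\RR H'(t)^2(\sinh\lambda_+t-c_*)\,dt=0$, and set
\[ \Phi(z)\triangleq\int_z^\infty H'(t)^2(\sinh\lambda_+t-c_*)\,dt. \]
This function increases and then decreases, so it is positive. Also $\Phi\asymp H'^2\cosh\lambda_+z$ and $|\Phi'|+|\Phi''|\le C\Phi$. By Lemma \ref{lemm:harnack}, where $r$ is small,
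\[ \cL\Phi(z)=\Phi''-2G'(u)\Phi'+O(r\Phi)=-\lambda_+H'^2\cosh\lambda_+z+O(r\Phi)\le-c\Phi. \]
Fix $\eta<\frac14$ so small that this holds in the box
\[ |x-x_0|\le T^2,\qquad-\tfrac12d_-(x_0)+K\le y\le\tfrac12d_+(x_0)-K. \]
For a small $\mu>0$, the function $\Psi=e^{CT}\Phi(z)\cosh(\mu(x-x_0))/\cosh(\mu T^2)$ satisfies $\cL\Psi\le0$ there. On the vertical sides $\Psi\ge1+P$, while at $x=x_0$ we have $\Psi\le e^{-cT^2}=o(b_\pm)$.

On the top and bottom sides, $P\le G(u)^2\le Cb_\pm$. Hence $P\le C(b_++b_-)+\Psi$ in the box. Since $x_0$ is arbitrary, $P\le C(b_++b_-)$ along $y=0$. In the upper half of the box, the maximum principle now gives $P\le Cb_++C(b_++b_-)\Phi(z)+\Psi$, and likewise in the lower half. This proves (1), the last $2K$ units being covered by Lemma \ref{lemm:harnack}.

Suppose $d_+(x_0)\le T-1$. By the claim, $\nabla z$ changes by at least $1$ within distance $2K+1$ of each point of the top side. By Lemma \ref{lemm:harnack}, $r\ge c$ on that side, so $P\ge cb_+$ there. Take $C$ so large that $C\Phi(z)\ge1$ on $y=0$. Then $P\ge cb_+(1-C\Phi(z))-\Psi$ in the upper half of the box. Thus $P\ge cb_+/2$ at a bounded height above $x_0$, and Lemma \ref{lemm:harnack} gives $r(x_0,f(x_0))\ge cb_+$. The sign $-$ is analogous, and the assertion on $z_y$ is part of the claim.
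\end{proof}

By Lemma \ref{lemm:gap}(3) and Proposition \ref{prop:defect}, on the inner part of $J$
\begin{equation}\label{eq:comparable}
r,\quad\beta^2,\quad b_++b_-\qquad\text{are comparable, up to additive errors }O(e^{-cT}).
\end{equation}
Note that $e^{-cT}$ is smaller than any power of $1/L$. The function $b_++b_-$ is convex, so it is at least its value at $0$ on one side of $0$. Taking $\Lambda=2$, we obtain:

\begin{coro}\label{coro:persist}
Let $J$ be $2$-flat with midpoint $p$, and suppose $r(p)\ge L^{-3}$. Then $\min\{\sqrt r,\beta\}\ge c\sqrt{r(p)}$ on one of the two subarcs of length $L/2$ that start at $p$, where $c=c(W)$.
\end{coro}

We next identify the force on $J$. Write $\sigma\triangleq\int_\RR H'^2$.

\begin{lemm}\label{lemm:limit}
Take solutions and $\Lambda$-flat arcs with $L\to\infty$, and translate a point $p$ of each inner part to the origin. Along a subsequence, $u\to H(y)$ and
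\[ L^2P\to P_\infty(y)=a_-+\frac{a_+-a_-}{\sigma}\int_{-\infty}^yH'^2 \]
locally smoothly, where $0\le a_\pm\le C\lim L^2\beta_\pm(p)^2$. Moreover $L^2\kappa(p)\to(a_--a_+)/(2\sigma)$. In particular, on the inner part of a $\Lambda$-flat arc,
\begin{equation}\label{eq:onesided}
-\kappa\le C\beta_+^2+o(L^{-2}).
\end{equation}
\end{lemm}
\begin{proof}
By Proposition \ref{prop:defect}, $b_\pm\le CL^{-2}$, and $L^2P$ subconverges to a bounded nonnegative solution of $\Delta P_\infty=2G'(H(y))\partial_yP_\infty$ on $\RR^2$. Suppose $m=\sup\partial_xP_\infty>0$. Translating along a maximizing sequence gives a bounded solution of an equation with coefficients independent of $x$, whose $x$-derivative attains its maximum $m$. By the strong maximum principle that derivative is identically $m$, contradicting boundedness. The same applies to $-\partial_xP_\infty$. So $P_\infty$ depends only on $y$, and $P_\infty'$ is a multiple of $H'^2$. The bound on $a_\pm$ comes from Proposition \ref{prop:defect}(1) as $y\to\pm\infty$, together with Lemma \ref{lemm:gap}(3). The limit of $L^2\kappa$ comes from \eqref{eq:kappa}.
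\end{proof}

\begin{defi}
On the regular part of $\Sigma$, set
\[ V\triangleq\max\Big\{\frac{\lambda_+P}{4\sigma},\ \frac{\lambda_+|\kappa|}{2}\Big\}. \]
A $\Lambda$-flat arc is {\bf $\Lambda$-unstable} if $\int F'^2ds<\int VF^2ds$ for some Lipschitz function $F$ supported in its inner part.
\end{defi}

Note that $V\asymp r$ where $r\le\frac12$, with constants independent of $\Lambda$.

\begin{lemm}\label{lemm:test}
If $J$ is $\Lambda$-unstable, there is a Lipschitz function $\zeta$ with $\cQ(\zeta)<0$, supported over the inner part of $J$ in the region
\[ \Omega\triangleq\{-\tfrac12d_-(x)-K\le y\le\tfrac12d_+(x)+K\}. \]
\end{lemm}
\begin{proof}
Let $\varphi=u_y+\frac12G(u)=G(u)(z_y+\frac12)$. By \eqref{eq:LG},
\[ (-\Delta+W''(u))\varphi=\tfrac12G''(u)P. \]
Let $\chi(y)$ be a $1$-Lipschitz cutoff that equals $1$ for $|y|\le T/4$ and $0$ for $|y|\ge T/4+1$. Regard $F$ as a function of $x$. Define $\zeta=F(x)\chi(y)\varphi_+$ in $\Omega$, where $\varphi_+=\max\{\varphi,0\}$, and $\zeta=0$ elsewhere. By Proposition \ref{prop:defect}(2), at each point of the upper or lower boundary of $\Omega$ either $\chi=0$ or $\varphi<0$. So $\zeta$ is Lipschitz.

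In $\Omega$ we have $|\varphi|\le Ce^{-c|y|}$ and $P\le CL^{-2}$. Testing the equation for $\varphi$ with $F\chi\zeta$ gives
\[ \cQ(\zeta)=\int\big(mF'^2-nF^2\big)\,dx+O(e^{-cT})\int F^2dx, \]
where $m(x)=\int\chi^2\varphi_+^2\,dy$ and $n(x)=-\frac12\int\chi^2\varphi_+G''(u)P\,dy$ are integrals over the vertical sections of $\Omega$. Along a subsequence as in Lemma \ref{lemm:limit}, dominated convergence gives $m\to\frac94\sigma$ and
\[ L^2n\to-\frac34\int_\RR\big(G'(H)\big)'P_\infty\,dy=\frac34(\lambda_+a_++\lambda_-a_-). \]
Here we integrated by parts and used $\int G'(H)H'^2=\int H''H'=0$. The same lemma gives $\lim L^2V\le\lambda_+(a_++a_-)/(4\sigma)$. Since $\lambda_+\le\lambda_-$, we conclude that $n\ge3\sigma V-o(L^{-2})$, uniformly on the inner part. As $\int F^2\le CL^2\int F'^2$ and $ds=(1+o(1))dx$,
\[ \cQ(\zeta)\le\big(\tfrac94\sigma+o(1)\big)\int F'^2ds-3\sigma\int VF^2ds<0.\qedhere \]
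\end{proof}

The test functions of neighboring arcs may overlap. We control this by planarity.

\begin{defi}
Two disjoint arcs of $\Sigma$ {\bf face each other} if there is an open disk disjoint from $\Sigma$ whose boundary meets both arcs, and meets $\Sigma$ nowhere else.
\end{defi}

\begin{lemm}\label{lemm:face}
Let $p'\in\Sigma$ be within distance $O(1)$ of $(x_0,\pm d_\pm(x_0))$. Suppose $p'$ is the midpoint of an arc $J'\subset\Sigma$ of length $2T^3$ on which $r=O(L^{-2})$. Then $J'$ has slope $O(T^{-3})$, we have $\pm u>0$ between $J$ and $J'$ for $|x-x_0|\le T^2$, and the two arcs face each other.
\end{lemm}
\begin{proof}
The arc $J'$ has curvature $O(L^{-2})$, so it is within $o(1)$ of its tangent line at $p'$. By Lemma \ref{lemm:gap}(1) it misses the rectangle $|x-x_0|\le T^3$, $C\le\pm y\le d_\pm(x_0)-C$. This bounds its slope. By Lemma \ref{lemm:harnack}, over $|x-x_0|\le T^2$ there are no other zeros within a bounded distance of $J$ or $J'$. Hence there are none between them. Now inflate a disk tangent to $J$ at $(x_0,f(x_0))$ until it touches $J'$.
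\end{proof}

\begin{prop}\label{prop:count}
There are at most $6\ind(u)$ pairwise disjoint $\Lambda$-unstable arcs.
\end{prop}
\begin{proof}
Let $J$, $J'$ be two disjoint $\Lambda$-unstable arcs, with $L\le L'$, and suppose the supports of their test functions share a point $\bx$. In the coordinates of $J$, say $\bx=(x,y)$ with $y\ge0$. Lemma \ref{lemm:gap}(1), applied to $J'$, gives a point $p'$ of the inner part of $J'$ with
\[ |\bx-p'|\le|z(\bx)|+C\le y+C. \]
So the abscissa $x_0$ of $p'$ is within $T$ of $x$, and its height lies between $-C$ and $2y+C\le d_+(x_0)+C$. Since $p'\in\Sigma\setminus J$, \eqref{eq:strip} and Lemma \ref{lemm:gap}(1) force this height to be $d_+(x_0)+O(1)$. By Lemma \ref{lemm:face}, $J$ and $J'$ face each other.

On a finite family of disjoint arcs, facing defines a planar graph (Lemma \ref{lemm:planar}), which can be colored with six colors. Arcs of the same color have test functions with disjoint supports.
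\end{proof}

\section{Proof of Theorems \ref{theo:main} and \ref{theo:local}}

On an open arc $\gamma\subset\Sigma_\eps$, let $\delta\in(0,\infty]$ denote the distance along $\gamma$ to its ends.

\begin{lemm}\label{lemm:pick}
There are $c_1>0$ and $\Theta_0\ge4$, depending only on $W$, with these properties.
\begin{enumerate}
\item Let $\Theta\in(0,1]$, and let $\eps$ be small depending on $\Theta$. If $\int_\gamma\min\{\sqrt r,\beta\}\,ds<c_1\Theta$, then $r\le\Theta^2\delta^{-2}$ on $\gamma$.
\item Let $\Lambda\ge\Theta_0^2$, and let $\eps$ be small depending on $\Lambda$. If $\gamma$ contains no $\Lambda$-unstable arc, then $r\le\Theta_0^2\delta^{-2}$ on $\gamma$.
\end{enumerate}
In either case $\delta<\infty$ and $\int_\gamma|\kappa|\,ds\le\frac1{100}$. Thus $\gamma$ is neither infinite in both directions nor a closed curve with a point removed.
\end{lemm}
\begin{proof}
Suppose $\delta\sqrt r>\Theta$ somewhere, for some $\Theta>0$. The same then holds on a compact subarc, with its own function $\delta$. Let $p$ maximize $\delta\sqrt r$ there, and put $L=\Theta/(2\sqrt{r(p)})\ge\Theta/(2\sqrt\eps)$. On the arc $J\subset\gamma$ of length $2L$ centered at $p$, we have $r\le4r(p)=\Theta^2L^{-2}$.

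If $\Theta\le1$ and $\eps$ is small, Corollary \ref{coro:persist} applies to $J$ and gives $\int_J\min\{\sqrt r,\beta\}\ge c_1\Theta$. This proves (1).

If $\Theta=\Theta_0$, apply the corollary to the concentric subarc $J_1$ of length $1/\sqrt{r(p)}$. We get $\int_{J_1}V\ge c\sqrt{r(p)}$, with $c$ independent of $\Theta_0$. The function $F=(1-2|s|/L)_+$ is at least $\frac12$ on $J_1$, and $\int F'^2=8\sqrt{r(p)}/\Theta_0$. So $J$ is $\Lambda$-unstable if $\Theta_0$ is large. This proves (2).

The last assertions follow from $r>0$ and $|\kappa|\le C\min\{\eps,\Theta_0^2\delta^{-2}\}$.
\end{proof}

\subsection*{The upper bounds for the index}
Let $U$ be $\RR^2$ or $B_R$, and write $U_a$ for its open $a$-neighborhood. Given $\zeta\in C_c^\infty(U)$, put $v=\zeta/G(u)$. By \eqref{eq:LG},
\begin{equation}\label{eq:ground}
\cQ(\zeta)\ge\cD-C\int\omega v^2,\qquad\cD\triangleq\int G(u)^2|\nabla v|^2,\quad\omega\triangleq G(u)^3r.
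\end{equation}
Let $\bar v(p)$ be the mean of $v$ over $B_1(p)$. Let $A\ge1$, and let $Y$ be the $(A+4)$-neighborhood of $X_0$.

\begin{clai}
With $c,C$ independent of $A$ and $\eps$,
\begin{equation}\label{eq:trace}
\int\omega v^2\le C\int_{\Sigma_\eps}r\bar v^2\,ds+C\int_Yv^2+C\big(e^{-cA}+\eps e^{CA}\big)\cD.
\end{equation}
\end{clai}
\begin{proof}[Proof of claim]
Since $|\nabla\log\omega|\le C$, the left side is at most $C\int\omega(\bx)\big(\int_{B_1(\bx)}v^2\big)d\bx$. Points $\bx$ within $A+3$ of $X_0$ contribute at most $C\int_Yv^2$.

For any other $\bx$, let $p$, $t$ and $\lambda=\lambda_\pm$ be as in Lemma \ref{lemm:far}. On the $1$-neighborhood of the segment $[p,\bx]$ we have $G(u)\ge ce^{-\lambda t}$. The Poincar\'e inequality on this convex set gives
\[ \int_{B_1(\bx)}v^2\le C\bar v(p)^2+C(1+t)^2e^{2\lambda t}\int_{B_{t+1}(\bx)}G(u)^2|\nabla v|^2. \]
By Lemma \ref{lemm:far},
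\[ \omega(\bx)\le Ce^{-ct}r(p),\qquad(1+t)^2e^{2\lambda t}\omega(\bx)\le Ce^{-2ct}r(\bx). \]
Either $t\ge A$, or else $p\in\Sigma_\eps$ and $r(\bx)\le\eps e^{CA}$. In both cases $e^{-ct}r(\bx)\le e^{-cA}+\eps e^{CA}$. Also, $e^{-ct}\le Ce^{-c|\bx-\bx'|}$ for all $\bx'\in B_{t+1}(\bx)$. Integrating in $\bx$, we find that these points contribute at most
\[ C\sum_Q\sup_{\Sigma\cap Q}r\bar v^2+C\big(e^{-cA}+\eps e^{CA}\big)\cD. \]
If $p\in\Sigma$ is within $3$ of $X_0$, then $B_1(p)\subset Y$. Otherwise $p$ is the midpoint of an arc of $\Sigma_\eps$ of length $2$, and $r(p)\bar v(p)^2$ is at most $C$ times the integral of $r\bar v^2+\eps|\nabla\bar v|^2$ over that arc. Finally,
\begin{equation}\label{eq:vbar}
\int_{\Sigma_\eps}|\nabla\bar v|^2ds\le C\cD,
\end{equation}
because $\Sigma_\eps$ has bounded length in unit disks. The claim follows.
\end{proof}

Fix $\Theta$ small, then $A$ large, then $\eps$ small, all depending only on $W$. We will show that
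\begin{equation}\label{eq:upper}
\ind(u;U)\le C\,|X_0\cap U_{A+5}|+C\int_{\Sigma_\eps\cap U_1}\min\{\sqrt r,\beta\}\,ds.
\end{equation}
We may assume that the right side is finite. Cut the components of $\Sigma_\eps\cap U_1$ into open arcs that satisfy the hypothesis of Lemma \ref{lemm:pick}(1). By that lemma, a component whose integral is below $c_1\Theta$ is not closed, and needs no cut. So the number of cuts is at most $C$ times the integral in \eqref{eq:upper}.

Require that $\bar v=0$ at all endpoints of these arcs; this is automatic on $\partial U_1$. By Hardy's inequality and \eqref{eq:vbar},
\[ \int_{\Sigma_\eps}r\bar v^2ds\le4\Theta^2\int_{\Sigma_\eps}|\nabla\bar v|^2ds\le C\Theta^2\cD. \]
Require also that $v$ have mean zero on each square of a fine grid that meets both $U$ and $Y$. Since $G(u)\ge ce^{-CA}$ on these squares, a mesh depending only on $W$ ensures $\int_Yv^2\le\Theta^2\cD$. Under these linear conditions, \eqref{eq:ground} and \eqref{eq:trace} give $\cQ(\zeta)\ge0$. Counting the conditions proves \eqref{eq:upper}.

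The function $G(u)^2\sqrt r$ has bounded logarithmic gradient. So the right side of \eqref{eq:upper} is at most $C\cA(u;U_{A+6})\le C\cA(u;U)$.

To bound it by $C\cN(u)$ as well, it suffices to check that $\beta\ge c(\eps)$ on $X_0$. If not, there are solutions and zeros at which $r\ge\eps$ and $\varrho_\pm\to\infty$. The disks in Definition \ref{defi:AN} are externally tangent, so by \eqref{eq:far} a limit solution satisfies the hypothesis of (F3), after a rotation. It is therefore heteroclinic, contradicting $r\ge\eps$. This proves the upper bounds for the index in both theorems.

\subsection*{The lower bounds for the index}
Let $I=\ind(u)<\infty$. Put $M=e^{48}$ and $\Lambda=16\Theta_0^2M^2$, and fix a new $\eps$ as in Lemma \ref{lemm:pick}(2).

By (F2) and compactness, there is $R_0$ such that $\ind(u;B_{R_0}(p))\ge1$ for all $p\in X_0$. Hence $|X_0|\le CI$.

Call a finite set $X$ with $X_0\subseteq X\subseteq X_0\cup\Sigma_\eps$ {\bf admissible} if $\Sigma_\eps\setminus X$ contains no $\Lambda$-unstable arc. Recall Gallai's observation: a family of compact intervals on a line or circle with at most $n$ pairwise disjoint members can be pierced by $n+1$ points. Apply it to each component of $\Sigma_\eps$ that contains a $\Lambda$-unstable arc. By Proposition \ref{prop:count}, we get an admissible $X$ with $|X|\le CI$.

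Let $X$ be any admissible set, and put $h=1+\dist(\cdot,X)$. By Lemma \ref{lemm:pick}(2), every component of $\Sigma_\eps\setminus X$ is an arc with at least one endpoint. So there are at most $C|X|$ components, which we call the {\bf pieces}. On each piece $h\le\delta+2$. If $\delta(p)$ is large, the subarc of length $\delta(p)$ centered at $p$ is $\Theta_0^2$-flat. Hence \eqref{eq:comparable} gives
\begin{gather}
r+V+\beta^2\le C(1+\delta)^{-2}\quad\text{on each piece},\label{eq:decay}\\
\sqrt r\le C\beta+Ch^{-3},\qquad\beta\le C\sqrt r+Ch^{-3}\quad\text{on }\Sigma,\label{eq:exchange}
\end{gather}
the inequalities being trivial where $\delta$, respectively $h$, is bounded. The errors are harmless, because
\begin{equation}\label{eq:error}
\int_{\Sigma_\eps}h^{-3}ds\le C\sum_Q\sup_Qh^{-3}\le C|X|.
\end{equation}

We want to show that $\int_{\Sigma_\eps}\beta\,ds\le CI$. The bound \eqref{eq:decay} misses this by a logarithm. We remove the logarithm using the size of the constant in the next estimate.

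\begin{clai}
Let $s\in(0,2\ell)$ be arclength on a subarc of a piece. For $\iota=+$ and $0<s_0<s_1\le\frac32\ell$,
\begin{equation}\label{eq:hardy}
\lambda_\iota\int_{s_0}^{s_1}s\max\{\iota\kappa,0\}\,ds\le\frac23\log\frac{s_1}{s_0}+C.
\end{equation}
\end{clai}
\begin{proof}[Proof of claim]
Let $a$ be large, with $Ma\le\ell$. Let $F=\sqrt s$ on $[a,Ma]$, extended linearly so as to vanish at $a/2$ and at $3Ma/2$. On the arc $[a/4,7Ma/4]$ we have $r\le16\Theta_0^2a^{-2}$. So this arc is $\Lambda$-flat, and $F$ is supported in its inner part. As it is not $\Lambda$-unstable,
\[ \int_a^{Ma}sV\,ds\le\int F'^2ds=\tfrac14\log M+4=\tfrac13\log M. \]
Sum over consecutive intervals $[a,Ma]\subset[s_0,s_1]$. By \eqref{eq:decay} and $\delta\ge s/3$, the remainder of $[s_0,s_1]$ contributes at most $C$. Finally, $\lambda_+|\kappa|\le2V$.
\end{proof}

\begin{clai}
Let $\iota\in\{+,-\}$. If \eqref{eq:hardy} holds for all subarcs of all pieces, then $\int_{\Sigma_\eps}\beta_\iota\,ds\le C|X|$.
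\end{clai}
\begin{proof}[Proof of claim]
Let $p$ lie on a piece $\gamma$, with $h(p)$ large. Put $L=h(p)/4$ and $T=(\log L)^2$. The subarc of length $2L$ centered at $p$ is $\Theta_0^2$-flat. If $\varrho_\iota(p)\ge T/4$, then $\beta_\iota(p)\le h(p)^{-3}$. By \eqref{eq:error}, we may ignore such points, as well as those where $h$ is bounded.

Otherwise, parts (3) and (2) of Lemma \ref{lemm:gap} provide a zero $p'$ within $O(1)$ of $(0,\iota d_\iota(0))$. As $h(p')\ge3L$, it lies on a piece $\gamma'$, and Lemma \ref{lemm:face} applies by \eqref{eq:decay}. We have $\gamma'\ne\gamma$, since the chord $pp'$ is almost normal to $\gamma$, whose total curvature is at most $\frac1{100}$. Thus $\gamma$ and $\gamma'$ face each other. By Lemma \ref{lemm:planar} and Euler's formula, there are at most $C|X|$ such pairs. It remains to fix $(\gamma,\gamma')$ and to show that the set $Z\subset\gamma$ of the corresponding points $p$ contributes at most $C$.

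Take the $x$-axis parallel to the tangent of $\gamma$ at its midpoint, or to the limiting tangent if $\gamma$ is infinite. Orient the $y$-axis so that $\iota u>0$ just above $\gamma$. Both pieces have total curvature at most $\frac1{100}$ and they are almost parallel at one place. So they are graphs of functions $f_1$, $f_2$ with slopes at most $\frac1{40}$, and $f_1<f_2$ on their common interval of definition, which is bounded or a half-line. On that interval put $g=-\lambda_\iota(f_2-f_1)$. Since $\iota u>0$ just below $\gamma'$,
\begin{equation}\label{eq:g}
g''=\lambda_\iota\big(\iota\kappa_\gamma(1+f_1'^2)^{3/2}+\iota\kappa_{\gamma'}(1+f_2'^2)^{3/2}\big).
\end{equation}
By \eqref{eq:decay}, the slope of $\gamma$ at $p\in Z$ is $O(1/\delta(p))=O(1/L)$. The present axes therefore differ from those of the flat arc at $p$ by a rotation of angle $O(1/L)$. By Lemmas \ref{lemm:gap}(3) and \ref{lemm:face}, $f_2-f_1=2\varrho_\iota(p)+O(1)$ at the abscissa of $p$. That is,
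\begin{equation}\label{eq:onZ}
e^{g/2}\asymp\beta_\iota\le C/\delta\quad\text{on }Z.
\end{equation}

If the common interval is bounded, treat its two halves separately, and let $\ell$ be half its length. If it is a half-line, let $\ell$ be arbitrarily large. Use the distance $s\in(0,\ell]$ to the nearer endpoint as the variable. By \eqref{eq:g}, and by \eqref{eq:hardy} for each of the two pieces,
\[ \int_{s_0}^{s_1}s\max\{g'',0\}\,ds\le\frac32\log\frac{s_1}{s_0}+C\qquad(0<s_0<s_1\le\ell). \]
Here the change from $\frac43$ to $\frac32$ absorbs the effect of the slopes. Since $s\le\delta$, \eqref{eq:onZ} shows that $se^{g/2}\le C$ on $Z$. Lemma \ref{lemm:ode} now bounds the contribution of $Z$ by $C$.
\end{proof}

The two claims give $\int_{\Sigma_\eps}\beta_+\,ds\le CI$. To treat $\beta_-$, add at most $CI$ points to $X$ so that $\int_\gamma\beta_+\,ds\le1$ on every piece. The enlarged set is admissible. By \eqref{eq:onesided} and \eqref{eq:decay}, on its pieces
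\[ -\kappa\le C\beta_+\delta^{-1}+o(\delta^{-2})\qquad\text{as }\delta\to\infty, \]
while $|\kappa|\le C$ everywhere on them. Since $s\le3\delta$ in \eqref{eq:hardy}, that estimate now holds for $\iota=-$ too. The second claim gives $\int_{\Sigma_\eps}\beta_-\,ds\le CI$.

By \eqref{eq:exchange} and \eqref{eq:error}, $\int_{\Sigma_\eps}\sqrt r\,ds\le CI$. Then \eqref{eq:A.nodal} gives $\cA(u)\le C\sum_Q\sup_{\Sigma\cap Q}\sqrt r\le CI$. Using \eqref{eq:exchange} and \eqref{eq:error} once more, $\cN(u)\le CI$. This completes the proof of Theorem \ref{theo:main}.

\medskip

It remains to prove the second inequality of Theorem \ref{theo:local}, which is trivial for bounded $R$. For large $R$, discard the points of $X_0$ outside $B_{R+1}$, add to $X_0$ a maximal $1$-separated subset of $\partial B_R$, and keep only the part of the resulting $\Sigma_\eps$ that lies in $B_R$. Then repeat the argument above, with these observations.
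\begin{enumerate}
\item The disks $B_{R_0}(p)$ and the test functions of Lemma \ref{lemm:test} lie in $B_{2R}$. So $|X|\le C(\ind(u;B_{2R})+R)$.
\item Since $h\le2+\dist(\cdot,\partial B_R)$, the zero $p'$ in the last claim lies in $B_R$.
\item By \eqref{eq:far2}, the points of $B_R$ whose nearest zero is outside $B_R$ contribute at most $CR$ to $\cA(u;B_R)$. The others are estimated as in \eqref{eq:A.nodal}.
\end{enumerate}
This proves Theorem \ref{theo:local}.

\begin{proof}[Proof of Corollary \ref{coro:main}]
The equivalences follow from Theorem \ref{theo:main}. The covering consists of the pieces and the unit disks centered on $X$. By \eqref{eq:far}, the energy density is at most $Ce^{-c\dist(\cdot,\Sigma)}$. Each member of the covering is a unit disk or a Lipschitz graph, so it accounts for at most $CR$ of the energy in a disk of radius $R$.
\end{proof}

\appendix

\section{Two elementary lemmas}

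The first is the usual argument for the planarity of Delaunay graphs.

\begin{lemm}\label{lemm:planar}
Given finitely many pairwise disjoint arcs of $\Sigma$, the graph that joins two of them when they face each other is planar.
\end{lemm}
\begin{proof}
For each facing pair choose a disk as in the definition, and join the two arcs by two of its radii. Distinct pairs have distinct disks, hence distinct centers. Suppose that radii $[o,p]$ and $[o',p']$ of distinct disks meet at $\bx\notin\Sigma$, say with $\bx\ne o$. Then $p$ is the unique point of $\Sigma$ nearest to $\bx$, so $p'=p$. One disk then lies inside the other, and its boundary meets $\Sigma$ only at $p$, which is impossible. So the connecting paths are disjoint away from $\Sigma$. Now contract, in each arc, a compact subarc containing the endpoints of these paths.
\end{proof}

\begin{lemm}\label{lemm:ode}
Let $g\in C^2((0,\ell])$ satisfy
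\[ \int_{s_0}^{s_1}s\max\{g'',0\}\,ds\le\frac32\log\frac{s_1}{s_0}+C_0\qquad(0<s_0<s_1\le\ell), \]
and let $Z=\{s:se^{g(s)/2}\le C_0\}$. Then $\int_Ze^{g/2}ds\le C(C_0)$.
\end{lemm}
\begin{proof}
Let $s_*$ be the supremum of the $s\in(0,\ell]$ with $sg'(s)\ge-4$, or $0$ if there are none. If $s_1\in Z$ and $s_1>s_*$, then $s^2e^{g/2}$ decreases on $[s_1,\ell]$. Hence $\int_{s_1}^\ell e^{g/2}\le s_1e^{g(s_1)/2}\le C_0$.

Now let $s_1\in Z$ with $s_1\le s_*$. Summing the hypothesis over dyadic intervals gives
\[ g'(s_1)\ge g'(s_*)-\int_{s_1}^{s_*}\max\{g'',0\}\,ds\ge-C/s_1. \]
So for $s_0<s_1$,
\[ g(s_0)=g(s_1)-(s_1-s_0)g'(s_1)+\int_{s_0}^{s_1}(s-s_0)g''\,ds\le g(s_1)+\frac32\log\frac{s_1}{s_0}+C. \]
Since $s^{-3/4}$ is integrable at $0$, we get $\int_0^{s_1}e^{g/2}\le Cs_1e^{g(s_1)/2}\le C$. As $s_1$ was arbitrary in both cases, the lemma follows.
\end{proof}

\end{document}
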